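\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\JJ{\mathcal J}
\def\MM{\mathcal M}
\def\FF{\mathcal F}
\def\GG{\mathcal G}
\def\HH{\mathcal H}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\ZZ{\mathcal Z}
\def\UU{\mathcal U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\title[The problems of Vasconcelos and Bouvier]{Non-noetherian Cohen--Macaulay domains and the problems of Vasconcelos and Bouvier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

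\begin{abstract}
We show that neither coherence nor unique factorization forces a non-noetherian Cohen--Macaulay domain to have the dimension theory of a noetherian ring. We construct a one-dimensional coherent local domain whose integral closure is not a Pr\"ufer domain and whose polynomial ring is not coherent. This answers a question of Vasconcelos. We then show that the completed cone over the Fargues--Fontaine curve is a two-dimensional factorial domain $R$ with $\dim R[X]=4$, which proves Bouvier's conjecture. The ring $R$ is $2$-subperfect in the sense of Fuchs--Olberding. A union of such cones is a coherent regular local domain of dimension two whose polynomial ring again has dimension four.
\end{abstract}

\maketitle

\section{Introduction}

Much of the usefulness of Cohen--Macaulay rings comes from the fact that indeterminates can be adjoined to them freely. Behind this fact lies the formula
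$$\dim A[X_1,\dots,X_m]=\dim A+m,$$
valid for every noetherian ring $A$. A finite-dimensional domain that satisfies it for all $m$ is called a \emph{Jaffard domain} \cite{ABDFK}.

Polynomial extensions are a weak point of the non-noetherian theories of Cohen--Macaulay rings (for these, see \cite{HM}, \cite{AT}, \cite{FO}). Ando \cite{An} has recently shown that they do not preserve the property defined by Hamilton and Marley. The $n$-subperfect rings of Fuchs and Olberding \cite{FO} stay much closer to the noetherian case, yet they are not preserved either. The example in \cite[Section 8]{FO} is a domain $F+YK[[Y]]$ with $K$ transcendental over $F$. It is $1$-subperfect, but the formula above fails for it.

This domain is neither coherent nor factorial. One may hope that one of these two classical finiteness conditions excludes such behavior. In the lowest dimensions where the issue arises, this leads to two old problems. \smallskip

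(a) (Vasconcelos; see \cite{GV}, \cite{G}, \cite{CG}.) Is the integral closure of a one-dimensional coherent domain a Pr\"ufer domain? Equivalently, is every such domain Jaffard?

(b) (Bouvier; see \cite{BK}, \cite{BoK}.) Is there a finite-dimensional Krull domain, or even a factorial domain, that is not Jaffard? Bouvier conjectured that there is. \smallskip

Question (a) asks for a coherent version of the Krull--Akizuki theorem. The answer is known to be affirmative under stronger hypotheses, for instance if all overrings are coherent \cite{P}. As for (b), Bouchiba and Kabbaj \cite{BoK} examine the known non-noetherian Krull domains of finite dimension and find no example among them. We know of no earlier solution to either problem.

In this note we settle both, by means of local domains in which every proper ideal has grade equal to its height. \smallskip

$\bullet$ Over every field there is a one-dimensional coherent local domain $D$ whose integral closure is not Pr\"ufer. It satisfies $\dim D[X_1,\dots,X_m]=2m+1$ for all $m$ (Theorem \ref{vasc}).

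$\bullet$ The polynomial ring $D[X]$ is not coherent (Theorem \ref{noncoh}).

$\bullet$ There is a two-dimensional factorial local domain $R$ that is $2$-subperfect and satisfies $\dim R[X_1,\dots,X_m]=2m+2$ for all $m$ (Theorem \ref{bouvier}).

$\bullet$ There is a two-dimensional coherent local domain $W$ of weak global dimension two that satisfies $\dim W[X_1,\dots,X_m]=2m+2$ for all $m$ (Theorem \ref{regular}).

$\bullet$ Krull's height theorem and the equality of grade and height both fail in each of $D[X]$, $R[X]$ and $W[X]$ (Corollary \ref{poly}). \smallskip

The dimensions of $R$ and $W$ are the least possible, since one-dimensional Krull domains are Dedekind and one-dimensional coherent regular domains are Pr\"ufer.

The ring $D$ is a limit of plane curve singularities whose multiplicities tend to infinity. It is coherent because the number of relations of an ideal on a plane curve has a bound independent of the curve. This uniform coherence goes back to Soublin \cite{So}, who used it to find a coherent ring with a non-coherent polynomial ring; Alfonsi \cite{Al} obtained a local domain of this kind. The difficulty is to bring the dimension down to one. We do so by measuring orders of vanishing on the scale of the conductor, inverting the elements of smaller order and discarding those of larger order. The last step is a rescaled form of Schoutens' cataproduct \cite{Sc}.

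For $R$ we look for a factorial domain having $F+YK[[Y]]$ as a hypersurface section. The power series ring in two variables is the completed cone over the projective line. The curve of Fargues and Fontaine \cite{FF} shares enough cohomological properties with the line for its cone to be factorial of dimension two, but its residue fields are transcendental over its field of constants. The arguments on the cone adapt the familiar ones for rational surface singularities \cite{Li}, together with Langton's elementary modifications \cite{La}. We use the properties of the curve only as listed in Lemma \ref{curve}.

\section{Definitions and Notations}

Rings are commutative, and local rings need not be noetherian. We write $Q(A)$ for the total ring of quotients of $A$, and $\dim$ for Krull dimension. A ring is \emph{coherent} if its finitely generated ideals are finitely presented. In that case $(aA:b)$ is finitely generated for all $a,b\in A$. A coherent ring is \emph{regular} if its finitely generated ideals have finite projective dimension. The \emph{grade} of a proper ideal is the supremum of the lengths of the regular sequences in it. It never exceeds the height.

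Following \cite{FO}, a ring $A$ is \emph{$n$-subperfect} if all its maximal regular sequences have length $n$, and $Q(A/I)$ is perfect in the sense of Bass whenever $I$ is generated by a (possibly empty) regular sequence. Artinian rings are perfect, and so are local rings with nilpotent maximal ideal.

Let $(A,\m)$ be a local domain. We call $\xi_1,\dots,\xi_m\in Q(A)$ \emph{independent} if every polynomial in $A[X_1,\dots,X_m]$ that vanishes at $(\xi_1,\dots,\xi_m)$ has all its coefficients in $\m$. We record the standard consequence for dimension.

\begin{lemma}\label{chain}
Suppose the local domain $(A,\m)$ is not a field and has $m$ independent elements in $Q(A)$. Then
$$\hgt\m[X_1,\dots,X_m]\ge m+1\quad\text{and}\quad\dim A[X_1,\dots,X_m]\ge 2m+1.$$
If $\dim A=1$, then $\dim A[X_1,\dots,X_m]=2m+1$.
\end{lemma}

\begin{proof}
Let $Q_i$ be the contraction to $A[X_1,\dots,X_m]$ of the prime ideal $(X_1-\xi_1,\dots,X_i-\xi_i)$ of $Q(A)[X_1,\dots,X_m]$. The chain $0\subset Q_1\subset\dots\subset Q_m$ is strict. By independence, $Q_m\subseteq\m[X_1,\dots,X_m]$, and this inclusion is strict since $Q_m\cap A=0$. Adjoining $X_1,\dots,X_m$ one at a time gives $m$ further steps. For the last claim, note that a chain contains at most $m+1$ primes lying over any given prime of $A$.
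\end{proof}

\section{Coherent Domains of Dimension One}

Let $k_0$ be any field, and let $k=k_0(u)$ with $u$ an indeterminate. For $N\ge1$ put $K_N=k(\theta_N)$, where $\theta_N^N=u$. Then $1,\theta_N,\dots,\theta_N^{N-1}$ is a basis of $K_N$ over $k$. Inside the discrete valuation ring $V_N=K_N[[t]]$ consider
$$D_N=\Big\{\sum_{n\ge0}c_nt^n:\ c_n\in k+k\theta_N+\dots+k\theta_N^n\Big\}.$$
This is the image of $k[[s,t]]$ under $s\mapsto\theta_Nt$. The kernel of that map is a prime ideal which is neither zero nor maximal, so it is principal, say generated by $f_N$. Observe that $t^NV_N\subseteq D_N$.

\begin{lemma}\label{uniform}
For any $a_1,\dots,a_n\in D_N$, the module of relations among $a_1,\dots,a_n$ is generated by $n$ elements.
\end{lemma}

\begin{proof}
Lift the $a_i$ to elements $\tilde a_i$ of $k[[s,t]]$. This is a local ring of global dimension two, so the relations among $\tilde a_1,\dots,\tilde a_n,f_N$ form a free module, of rank $n$. Dropping the last coordinate and reducing modulo $f_N$ maps this module onto the module of relations among the $a_i$.
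\end{proof}

Fix a non-principal ultrafilter $\UU$ on the positive integers. The phrase ``almost all $N$'' refers to $\UU$. Let $D^*\subseteq V^*$ be the ultraproducts of the $D_N$ and of the $V_N$. For $a=(a_N)\in V^*$ define
$$w(a)=\lim_{\UU}\frac{\ord_t a_N}{N}\in[0,\infty].$$
Then $w(ab)=w(a)+w(b)$ and $w(a+b)\ge\min\{w(a),w(b)\}$. Since $t^NV_N\subseteq D_N$, for $a,b\in V^*$ we have
\begin{equation}\label{cond}
w(b)<\infty\ \text{ and }\ w(a)>w(b)+1\quad\Longrightarrow\quad a\in bD^*.
\end{equation}
The sets
$$\p=\{a\in V^*:w(a)=\infty\},\qquad \q=\{a\in D^*:w(a)>0\}$$
are prime ideals of $V^*$ and $D^*$, respectively. By \eqref{cond}, $\p\subseteq D^*$, and the domains $D^*/\p\subseteq V^*/\p$ have the same field of quotients. Our ring is
$$D=(D^*/\p)_{\q/\p}.$$
The function $w$ induces a real valuation on $Q(D)$. It is non-negative on $D$, and an element of $D$ has positive value exactly when it lies in the maximal ideal $\m$. By \eqref{cond}, every element of $Q(D)$ of value greater than $1$ belongs to $D$.

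\begin{lemma}\label{Dcoh}
$D$ is a coherent local domain of dimension one.
\end{lemma}

\begin{proof}
The element $(t^N)_N$ has value $1$, so $\m\ne0$. If $a,b\in\m$ are non-zero, then $w(a^n/b)>1$ for large $n$, whence $a^n\in bD$. Thus $\dim D=1$.

Coherence passes to localizations, so it suffices to prove it for $D^*/\p$. Let $a_1,\dots,a_n\in D^*\setminus\p$. For each $N$, Lemma \ref{uniform} provides $n$ generators for the relations among $a_{1,N},\dots,a_{n,N}$. A relation in $D^*$ is represented by relations in $D_N$ for almost all $N$. Hence the resulting $n$ vectors over $D^*$ generate all relations among the $a_i$ in $D^*$.

Now suppose that $\sum a_ib_i\in\p$ with $b_i\in D^*$. By \eqref{cond} we can write $\sum a_ib_i=a_1c$ with $c\in D^*$, and necessarily $c\in\p$. Then $(b_1-c,b_2,\dots,b_n)$ is a relation in $D^*$. So every relation modulo $\p$ lifts, and the same $n$ vectors generate the relations in $D^*/\p$.
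\end{proof}

Choose positive real numbers $\alpha_1,\alpha_2,\dots$ such that $1,\alpha_1,\alpha_2,\dots$ are linearly independent over $\mathbb Q$. Put $l_i(N)=\lfloor\alpha_iN\rfloor$, and let $\xi_i\in Q(D)$ be the image of the unit $(\theta_N^{\,l_i(N)})_N$ of $V^*$.

\begin{lemma}\label{indep}
For every $m$, the elements $\xi_1,\dots,\xi_m$ are independent.
\end{lemma}

\begin{proof}
Suppose not. After clearing denominators, we obtain finitely many $a_\nu\in D^*$, indexed by multi-indices $\nu$, such that
$$\min_\nu w(a_\nu)=0\qquad\text{and}\qquad\Big(\sum_\nu a_{\nu,N}\,\theta_N^{\,\nu\cdot l(N)}\Big)_N\in\p.$$
Here $\nu\cdot l(N)=\sum_i\nu_il_i(N)$. Let $e_N=\min_\nu\ord_ta_{\nu,N}$, so that $\lim_\UU e_N/N=0$. Let $c_{\nu,N}$ be the coefficient of $t^{e_N}$ in $a_{\nu,N}$. For almost all $N$ these coefficients are not all zero, and
\begin{equation}\label{lead}
\sum_\nu c_{\nu,N}\,\theta_N^{\,\nu\cdot l(N)}=0\quad\text{in }K_N.
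\end{equation}

The field $K_N$ is graded by $\mathbb Z/N\mathbb Z$, with components $k\theta_N^j$. By the definition of $D_N$, the $\nu$-th term of \eqref{lead} involves only the degrees
$$\nu\cdot l(N),\quad \nu\cdot l(N)+1,\quad\dots,\quad\nu\cdot l(N)+e_N\pmod N.$$
Now $\nu\cdot l(N)/N$ tends to $\sum_i\nu_i\alpha_i$, and these limits are pairwise distinct in $\mathbb R/\mathbb Z$. As $e_N/N$ tends to $0$ along $\UU$, the sets of degrees belonging to different $\nu$ are disjoint for almost all $N$. Therefore every term of \eqref{lead} is zero, a contradiction.
\end{proof}

We can now answer the question of Vasconcelos.

\begin{theorem}\label{vasc}
For every field $k_0$, the $k_0$-algebra $D$ is a one-dimensional coherent local domain whose integral closure is not a Pr\"ufer domain. Moreover,
$$\dim D[X_1,\dots,X_m]=2m+1\qquad\text{for all }m\ge0.$$
\end{theorem}

\begin{proof}
Lemmas \ref{chain}, \ref{Dcoh} and \ref{indep} give everything except the claim about the integral closure $\overline D$. The kernel of $D[X]\to D[\xi_1]$ is properly contained in $\m[X]$, which is not maximal. Hence $\dim D[\xi_1]\ge2$, and by integrality $\dim\overline D[\xi_1]\ge2$. But $\dim\overline D=1$, and overrings of a one-dimensional Pr\"ufer domain have dimension at most one.
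\end{proof}

\section{Basic Properties of the Completed Cone}

Let $E$ be a non-archimedean local field, for example $\mathbb Q_p$. Let $F$ be a complete algebraically closed non-archimedean field containing the residue field of $E$. We take $F$ of cardinality greater than $2^{\aleph_0}$. The following facts are due to Fargues and Fontaine \cite[Chapters 5, 6 and 8, especially Th\'eor\`emes 6.5.2 and 8.2.10]{FF}; see also \cite[Chapter II]{FS}. The \emph{slope} of a vector bundle is its degree divided by its rank.

\begin{lemma}\label{curve}
Associated with $E$ and $F$ there are an $E$-scheme $\Sigma=\Sigma_E$ and vector bundles $\OO(\lambda)$ on it, of slope $\lambda\in\mathbb Q$, with these properties. \smallskip

{\rm (a)} $\Sigma$ is an integral separated noetherian scheme of dimension one. The complement of any closed point is the spectrum of a principal ideal domain. The residue field at a closed point is a complete algebraically closed field with tilt $F$.

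{\rm (b)} The map $d\mapsto\OO(d)$ is an isomorphism $\mathbb Z\to\Pic\Sigma$, and every closed point has class $\OO(1)$.

{\rm (c)} $H^0(\Sigma,\OO)=E$, \ $H^0(\Sigma,\OO(\lambda))=0$ for $\lambda<0$, \ and $H^1(\Sigma,\OO(\lambda))=0$ for $\lambda\ge0$.

{\rm (d)} Every vector bundle is a direct sum of bundles $\OO(\lambda)$. The dual of $\OO(\lambda)$ is $\OO(-\lambda)$, and $\OO(\lambda)\otimes\OO(\mu)$ is a direct sum of copies of $\OO(\lambda+\mu)$.

{\rm (e)} If $E'/E$ is unramified of degree $h$, then $\Sigma_{E'}=\Sigma_E\otimes_EE'$, and the pullback of $\OO(\lambda)$ is a direct sum of copies of $\OO(h\lambda)$. \qed
\end{lemma}

Fix a closed point $x$, with residue field $C$. The tilt of $C$ has cardinality at most $|C|^{\aleph_0}$, so $|C|>2^{\aleph_0}=|E|$. In particular, \emph{$C$ has infinite transcendence degree over $E$.}

Consider the following sheaves on $\Sigma$:
$$\cA=\prod_{d\ge0}\OO(d),\qquad\JJ^n=\prod_{d\ge n}\OO(d)\quad(n\in\mathbb Z),\qquad\MM=\bigcup_n\JJ^n.$$
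Every non-empty proper open subset $U$ of $\Sigma$ is the spectrum of a principal ideal domain $B$. If $\tau$ generates $\OO(1)$ on $U$, then
$$\cA(U)=B[[\tau]],\qquad\JJ^n(U)=\tau^nB[[\tau]],\qquad\MM(U)=B[[\tau]][\tau^{-1}].$$
Thus $(\Sigma,\cA)$ is a noetherian formal scheme with ideal of definition $\JJ=\JJ^1$. The ring $B[[\tau]]$ is regular and factorial of dimension two, and its maximal ideals contain $\tau$. The restriction maps between these rings are flat.

By an \emph{$\cA$-bundle} we mean a locally free $\cA$-module $\FF$ of finite rank, and we write $\FF_0$ for the vector bundle $\FF/\JJ\FF$ on $\Sigma$. Since $B[[\tau]]$ has global dimension two, the kernel of a map between $\cA$-bundles is an $\cA$-bundle.

The \emph{completed cone} is the ring
$$R=H^0(\Sigma,\cA)=\prod_{d\ge0}H^0(\Sigma,\OO(d)).$$
The \emph{order} of a non-zero element is the degree of its first non-zero component. Orders add under multiplication, and the elements of order zero are the units. So $R$ is a local domain with residue field $E$. Write $R_{\ge n}$ for the ideal consisting of $0$ and the elements of order at least $n$, and put $\m=R_{\ge1}$.

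Cohomology can be computed on a cover by two of the sets $U$. Hence Lemma \ref{curve}(c) gives
\begin{equation}\label{coh}
H^0(\JJ^n)=R_{\ge n}\subseteq R\quad(n\in\mathbb Z),\qquad H^0(\MM)=R,\qquad H^1(\cA)=0.
\end{equation}
Note that $R_{\ge n}=R$ for $n\le0$.

\begin{lemma}\label{lift}
Let $\FF$ be an $\cA$-bundle. Suppose that the slopes of the summands $\OO(\lambda)$ of $\FF_0$ differ by at most $1$. Then $\FF\cong\FF_0\otimes_\OO\cA$. In particular, an invertible $\cA$-module $\FF$ with $\FF_0\cong\OO(n)$ is isomorphic to $\JJ^n$.
\end{lemma}

\begin{proof}
Put $\HH=\mathcal Hom_\cA(\FF,\FF_0\otimes\cA)$, so that $\HH_0=\mathcal End(\FF_0)$. For $d\ge1$ there is an exact sequence
$$0\to\HH_0\otimes\OO(d)\to\HH/\JJ^{d+1}\HH\to\HH/\JJ^d\HH\to0.$$
By Lemma \ref{curve}(d), its first term is a direct sum of bundles $\OO(\lambda)$ with $\lambda\ge0$, and so it has no $H^1$. Therefore the identity of $\FF_0$ lifts step by step to a global section of $\HH$. This homomorphism is an isomorphism modulo $\JJ$, hence an isomorphism.
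\end{proof}

\begin{lemma}\label{section}
Let $t\in H^0(\Sigma,\OO(1))$ have divisor $x$. Restriction to $x$ induces an isomorphism $R/tR\cong E+YC[[Y]]$.
\end{lemma}

\begin{proof}
A basis $Y$ of the fibre of $\OO(1)$ at $x$ gives exact sequences
$$0\to\OO(d-1)\xrightarrow{\ t\ }\OO(d)\to CY^d\to0.$$
By Lemma \ref{curve}(c), the map $H^0(\OO(d))\to CY^d$ is surjective for $d\ge1$. For $d=0$ it is the inclusion $E\subseteq C$. Take the product over all $d\ge0$.
\end{proof}

\section{A Factorial $2$-Subperfect Ring}

Call two non-zero elements of $R$ \emph{coprime} if every common divisor is a unit.

\begin{lemma}\label{coprime}
Let $f,h\in R$ be coprime. Then the relations between $f$ and $h$ are generated by $(h,-f)$, and $(f,h)R$ contains a power of $\m$.
\end{lemma}

\begin{proof}
Let $\LL\subseteq\cA$ be the invertible ideal generated, in each ring $B[[\tau]]$, by a greatest common divisor of $f$ and $h$. These local ideals agree on overlaps because the restriction maps are flat. We have $(f,h)\cA=\LL\ZZ$, where $\ZZ$ is locally either the unit ideal or an ideal of height two. As all maximal ideals of $B[[\tau]]$ contain $\tau$, there is $c$ with $\JJ^c\subseteq\ZZ$.

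Write $\LL=\JJ^a\LL'$, with $a\ge0$ and $\LL'$ an invertible ideal not contained in $\JJ$. The map $\LL'_0\to\OO$ is non-zero, so $\LL'_0\cong\OO(-e)$ with $e\ge0$. By Lemma \ref{lift}, the ideal $\LL'\JJ^e$ is free. Thus $\LL'\JJ^e=g\cA$ for some $g\in R$, and $g$ has order $e$. Using \eqref{coh}, we find
$$f,h\in H^0(\LL)=g\,H^0(\JJ^{a-e})\subseteq gR.$$
Hence $g$ is a unit. This means that $e=0$ and $\LL=\JJ^a$.

Locally, then, $f/\tau^a$ and $h/\tau^a$ are relatively prime elements of a factorial domain. So the sequence
$$0\to\JJ^{-a}\xrightarrow{(h,-f)}\cA^2\xrightarrow{(f,h)}\JJ^a\ZZ\to0$$
is exact. Since $H^0(\JJ^{-a})=R$, taking global sections proves the first assertion. For the second, tensor the sequence with $\JJ^a$. Its first term becomes $\cA$, and $H^1(\cA)=0$. Consequently,
$$(f,h)R_{\ge a}=H^0(\JJ^{2a}\ZZ)\supseteq R_{\ge2a+c}\supseteq\m^{2a+c}.\qedhere$$
\end{proof}

The next theorem proves Bouvier's conjecture.

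\begin{theorem}\label{bouvier}
The completed cone $R$ is a factorial local domain of dimension two, and it is $2$-subperfect. Moreover,
$$\dim R[X_1,\dots,X_m]=2m+2\qquad\text{for all }m\ge0.$$
\end{theorem}

\begin{proof}
By induction on the order, every non-zero non-unit is a product of irreducible elements. If $f$ is irreducible and does not divide $h$, then $f$ and $h$ are coprime. By Lemma \ref{coprime}, $h$ is then a non-zero-divisor modulo $f$. Hence $f$ is prime, and $R$ is factorial.

A non-zero prime ideal contains a prime element $f$. If it is larger than $fR$, then it equals $\m$ by Lemma \ref{coprime}. So $\dim R\le2$. Lemma \ref{section} provides the chain $0\subset tR\subset\m$, whence $\dim R=2$.

Next we verify that $R$ is $2$-subperfect. The ring $Q(R)$ is a field. If $f\in\m$ is non-zero, then $Q(R/fR)$ is the product of the artinian rings $R_{\pi R}/fR_{\pi R}$, where $\pi$ runs over the distinct prime factors of $f$. By prime avoidance, $f$ extends to a regular sequence of length two. The terms of any regular sequence $f,h$ are coprime, so $R/(f,h)R$ is local with nilpotent maximal ideal. This ring is therefore perfect, and the sequence is maximal.

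It remains to compute the dimensions of the polynomial rings. Let $\xi_1,\dots,\xi_m\in C$ be algebraically independent over $E$. They lie in the field of quotients of $R/tR=E+YC[[Y]]$. Setting $Y=0$ in a polynomial relation shows that they are independent. By Lemma \ref{chain},
$$\dim R[X_1,\dots,X_m]\ge1+\dim(R/tR)[X_1,\dots,X_m]\ge2m+2.$$
Conversely, in any chain of primes of $R[X_1,\dots,X_m]$, those not lying over $\m$ survive in $R_{\pi R}[X_1,\dots,X_m]$ for a single prime element $\pi$. Since $R_{\pi R}$ is a discrete valuation ring, there are at most $m+2$ of them. At most $m+1$ lie over $\m$. So the chain has length at most $2m+2$.
\end{proof}

\section{A Coherent Regular Ring}

Let $E=E_1\subseteq E_2\subseteq\cdots$ be the unramified extensions with $[E_j:E]=j!$. Write $\Sigma_j$, $\cA_j$, $\JJ_j$, $\MM_j$ and $R_j$ for the objects of Section 4 attached to $E_j$. Theorem \ref{bouvier} applies to each $R_j$.

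Using Lemma \ref{curve}(e), identify the pullback of $\OO(1)$ from $\Sigma_{j-1}$ with the bundle $\OO(j)$ on $\Sigma_j$. For $i\le j$ we obtain morphisms
$$(\Sigma_j,\cA_j)\to(\Sigma_i,\cA_i).$$
Locally these have the form $B[[\tau]]\to B'[[\tau']]$, where $B'=B\otimes_{E_i}E_j$, and $\tau$ maps to a unit of $B'$ times $\tau'^{\,j!/i!}$. Hence they are finite and flat, and $\MM_i$ pulls back to $\MM_j$. They induce local inclusions $R_i\subseteq R_j$. We define the local domain
$$W=\bigcup_{j\ge1}R_j.$$

\begin{lemma}\label{langton}
Let $\KK$ be an $\cA_i$-bundle. For some $j\ge i$, the pullback of $\KK\otimes\MM_i$ to $\Sigma_j$ is a free $\MM_j$-module of finite rank.
\end{lemma}

\begin{proof}
Let $r>0$ be the rank of $\KK$. Let $\mu^+$ and $\mu^-$ be the largest and smallest slopes of the summands of $\KK_0$. Suppose that $\mu^+-\mu^->1$. Write $\KK_0=\FF\oplus\GG$ with $\GG=\OO(\mu^-)$, and let $\KK'$ be the kernel of $\KK\to\GG$.

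Locally $\KK$ has a basis that lifts bases of $\FF$ and $\GG$. Multiplying the basis vectors of the second kind by $\tau$ gives a basis of $\KK'$. So $\KK'$ is an $\cA_i$-bundle with $\KK'\otimes\MM_i=\KK\otimes\MM_i$, and there is an exact sequence
$$0\to\GG\otimes\OO(1)\to\KK'_0\to\FF\to0.$$
The summands of the outer terms have slopes at most $\mu^+$. By Lemma \ref{curve}(c) and (d), there is no non-zero map $\OO(\lambda)\to\OO(\mu)$ for $\lambda>\mu$. Hence the summands of $\KK'_0$ also have slopes at most $\mu^+$. On the other hand, $\deg\KK'_0\ge\deg\KK_0+1$.

If we repeat this operation, the degree rises at each step but never exceeds $r\mu^+$. The process therefore stops, and we may assume that $\mu^+-\mu^-\le1$. Then $\KK\cong\KK_0\otimes\cA_i$ by Lemma \ref{lift}.

Choose $j$ such that $j!/i!$ is a common denominator for the slopes of the summands of $\KK_0$. By Lemma \ref{curve}(e), the pullback of $\KK_0$ to $\Sigma_j$ is a direct sum of line bundles. So the pullback of $\KK$ is a direct sum of modules $\JJ_j^n$. Finally, $\JJ_j^n\otimes\MM_j=\MM_j$.
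\end{proof}

\begin{proposition}\label{kernel}
The kernel of any homomorphism $\varphi:W^n\to W^l$ is free of finite rank.
\end{proposition}

\begin{proof}
The matrix of $\varphi$ has entries in some $R_i$. Let $\KK$ be the kernel of $\varphi:\cA_i^n\to\cA_i^l$, and choose $j$ as in Lemma \ref{langton}. By flatness we get an exact sequence
$$0\to\MM_j^r\xrightarrow{\ \psi\ }\MM_j^n\xrightarrow{\ \varphi\ }\MM_j^l.$$
By \eqref{coh}, the matrix $\psi$ has entries in $R_j$. Again by flatness, the same two matrices give an exact sequence over $\MM_{j'}$ for every $j'\ge j$. Taking global sections shows that $0\to R_{j'}^r\to R_{j'}^n\to R_{j'}^l$ is exact. Now pass to the union over $j'$.
\end{proof}

\begin{theorem}\label{regular}
$W$ is a coherent regular local domain of Krull dimension two and weak global dimension two. Every proper ideal of $W$ has grade equal to its height. Moreover,
$$\dim W[X_1,\dots,X_m]=2m+2\qquad\text{for all }m\ge0.$$
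\end{theorem}

\begin{proof}
By Proposition \ref{kernel}, $W$ is coherent, and its finitely presented modules have projective dimension at most two.

A finite strict chain of primes in a directed union of rings remains strict in one of them. So Theorem \ref{bouvier} gives $\dim W[X_1,\dots,X_m]\le2m+2$.

For the reverse inequality, choose compatible closed points $x_j\in\Sigma_j$ over $x$. Since $C$ is algebraically closed, they all have residue field $C$. Restriction to these points, as in Lemma \ref{section}, gives a homomorphism
$$W\to\bigcup_jC[[Y^{1/j!}]]$$
whose kernel contains $t$. Its image $A$ is a local domain containing $YC$. The constant terms of the elements of $A$ form the field $\bigcup_jE_j$, which is algebraic over $E$. Therefore elements of $C$ that are algebraically independent over $E$ are independent in $Q(A)$. By Lemma \ref{chain}, $\dim W[X_1,\dots,X_m]\ge1+(2m+1)$. The case $m=0$ says that $\dim W=2$.

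Let $t'\in H^0(\Sigma,\OO(1))$ have as its divisor a point other than $x$. Then $t$ and $t'$ are coprime in each $R_j$. Indeed, the first non-zero component of a common non-unit divisor would vanish at some point of $\Sigma_j$, and this would be a common zero of $t$ and $t'$. By Lemma \ref{coprime}, $t,t'$ is a regular sequence in each $R_j$, hence in $W$. In particular, the weak global dimension is exactly two. An ideal of height two contains a regular sequence $t^n,t'^{\,n}$, and an ideal of height one contains a non-zero element. This proves the claim about grade.
\end{proof}

\section{Polynomial Rings}

In each of $D$, $R$ and $W$, grade equals height for all proper ideals. This is clear for $D$, and for $R$ it follows from the regular sequence $t,t'$ just as for $W$. The property is lost when a single indeterminate is adjoined.

\begin{corollary}\label{poly}
Let $(A,\m)$ be one of the rings $D$, $R$, $W$, and let $n=\dim A$. The prime ideal $\m[X]$ of $A[X]$ is the radical of an ideal generated by a regular sequence of length $n$, but $\hgt\m[X]\ge n+1$.
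\end{corollary}

\begin{proof}
The ideal $\m$ is the radical of any non-zero proper principal ideal if $A=D$, and of $(t,t')A$ in the other two cases. For the height, apply Lemma \ref{chain} with $m=1$. It is applied to $D$ itself, and otherwise to the proper homomorphic image used in the proof of Theorem \ref{bouvier} or Theorem \ref{regular}.
\end{proof}

Thus even a factorial $n$-subperfect domain can have a polynomial ring that is not an extended Cohen--Macaulay ring in the sense of \cite{FO}. In dimension one, coherence can be lost as well.

\begin{theorem}\label{noncoh}
The polynomial ring $D[X]$ over the one-dimensional coherent domain $D$ is not coherent.
\end{theorem}

\begin{proof}
We use the notation of Section 3, with $\xi=\xi_1$. Let $P$ be the kernel of $D[X]\to D[\xi]$, and let $V\subseteq Q(D)$ be the valuation ring of $w$. Pick $c\in D$ with $w(c)=2$, so that $cV\subseteq D$. Put $\ell=c(X-\xi)\in D[X]$.

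If $g\in P$, then $g=(X-\xi)g_1$ with $g_1\in V[X]$. Hence $c^2g=\ell\cdot cg_1\in\ell D[X]$. Conversely, $c^2g\in\ell D[X]$ implies $g(\xi)=0$. This shows that $P=(\ell D[X]:c^2)$.

Suppose that $D[X]$ is coherent. Then $P$ is finitely generated, and $P\subseteq\m[X]$ by Lemma \ref{indep}. So there is $\varepsilon>0$ such that all coefficients of all elements of $P$ have value at least $\varepsilon$.

As $\alpha_1$ is irrational, there is $j\ge1$ for which the fractional part $\delta$ of $j\alpha_1$ satisfies $0<\delta<\varepsilon$. Let $r_N$ be the remainder of $jl_1(N)$ on division by $N$. Then $r_N/N$ tends to $\delta$, and
$$t^{r_N}\theta_N^{\,jl_1(N)}\in k\,\theta_N^{\,r_N}t^{r_N}\subseteq D_N.$$
Therefore the image $b\in D$ of $(t^{r_N})_N$ satisfies $b\xi^j\in D$ and $w(b)=\delta$. The polynomial $bX^j-b\xi^j$ lies in $P$ and has a coefficient of value less than $\varepsilon$, a contradiction.
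\end{proof}

\begin{remark}
Two refinements are not settled here. All three rings have infinite valuative dimension, and we do not know whether examples with finite valuative dimension exist. Nor do we know whether a two-dimensional domain that is both coherent and factorial can fail to be Jaffard.
\end{remark}

\end{document}
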